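\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Sp{\mathbb{S}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cA{\mathcal{A}}
\def\cM{\mathcal{M}}
\def\dd{\,\mathrm{d}}
\def\jy{\langle y\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Energy-critical bi-harmonic wave maps]
{Global regularity and scattering for energy-critical bi-harmonic wave maps into the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that bi-harmonic wave maps from $\R^{1+4}$ into the circle exist globally and scatter for all initial data of finite energy. The dimension is energy-critical, and neither smallness nor symmetry is assumed. Smooth data yield smooth solutions, and weak solutions which satisfy the energy inequality are unique.
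The equation has no conserved mass, no Galilean invariance and no finite speed of propagation, so the usual rigidity arguments for critical problems do not apply. We replace them by a Liouville theorem, which couples a Morawetz estimate with a time-averaged double Duhamel formula, and by a Carleman estimate, which excludes self-similar collapse.
\end{abstract}
\maketitle

\section{Introduction}\label{sec_intro}

Let $d,m\geq1$ and let $\Sp^m\subset\R^{m+1}$ be the unit sphere. A map $u:\R\times\R^d\to\Sp^m$ is a bi-harmonic wave map if it is stationary, among sphere-valued maps, for the action
$$
\Phi(u)=\frac12\iint|\partial_tu|^2-|\Delta u|^2\dd x\dd t.
$$
The corresponding Cauchy problem and its formally conserved energy read
\begin{align}\label{biwave}
&\partial_t^2u+\Delta^2u\perp T_u\Sp^m,\qquad u(0)=u_0,\quad\partial_tu(0)=u_1,\\
\nonumber
&E(u(t))=\frac12\int_{\R^d}|\partial_tu|^2+|\Delta u|^2\dd x.
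\end{align}
The scaling $u(\mu^2t,\mu x)$ preserves the energy precisely if $d=4$. We study this critical dimension for the target $\Sp^1\subset\C$. Second order wave maps into the circle reduce to a linear equation, but bi-harmonic wave maps do not. For $u=e^{i\theta}$ we have $|\Delta u|^2=|\Delta\theta|^2+|\nabla\theta|^4$, and \eqref{biwave} becomes
\begin{equation}\label{plate}
\partial_t^2\theta+\Delta^2\theta=2\dv\big(|\nabla\theta|^2\nabla\theta\big).
\end{equation}

Global weak solutions of \eqref{biwave} were constructed in \cite{HLS}, and local well-posedness in high regularity is due to \cite{HLSS}. Large smooth solutions are global for $d=1,2$, see \cite{S1}. For $d\geq3$, global regularity is shown in \cite{S2} for data which are small in a critical Besov space. Ba\v{n}as and Herr \cite{BH} approximate weak solutions by finite elements for $d\leq3$. Their simulations, which include circle-valued maps, illustrate that the bi-Laplacian keeps regular data from developing singularities in two dimensions. It is natural to ask whether this persists in the critical dimension, where concentration costs no energy.

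We answer this question for the circle. \emph{For $d=4$ and arbitrary data of finite energy, problem \eqref{biwave} with $m=1$ has a unique global solution. It is smooth if the data are, and its phase is asymptotic to free plate waves as $t\to\pm\infty$}, see Theorem~\ref{thm_main}. We know of no earlier global regularity theorem for energy-critical bi-harmonic wave maps which covers all large data.

For second order wave maps, the large data theory in the critical dimension \cite{ST,KS} relies on light cones. Equation \eqref{plate} is closer to the defocusing cubic Schr\"odinger equation on $\R^4$, for which scattering was proved in \cite{RV}, following \cite{CKSTT}. For the focusing problem see \cite{KM,KV,Dod}. All these proofs use the conservation of mass. In dimensions three and four, the non-radial ones also use an interaction Morawetz estimate. Both tools come from the phase and Galilean symmetries, which \eqref{plate} lacks. In addition, the Morawetz estimate for the plate operator \cite{LS} requires $d\geq5$. For subcritical beam equations in low dimensions, Pausader \cite{Pau} uses instead a virial identity orthogonal to the momentum. In our problem the momentum is not defined on the energy space. We also mention radial scattering for the related Boussinesq equation \cite{CGS}, and the recent non-radial results \cite{IKN,IN} for Schr\"odinger equations which conserve mass but are not Galilean invariant.

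We follow the concentration-compactness strategy of Kenig and Merle \cite{KM}. If the theorem fails, there is a minimal non-scattering solution whose length scale is either bounded or self-similar. The main difficulty is the first case. There the solution may shrink repeatedly and travel arbitrarily fast, so that it could escape any Morawetz estimate. As in \cite{Dod}, its mass in a ball of radius $R$ is $O(\log R)$. We show that this bound improves when the solution spends little time in the ball, and that a smaller mass in turn improves the Morawetz estimate. The resulting inequality can be iterated and forces the solution to vanish, without any control of its trajectory. The self-similar case, which for the Schr\"odinger equation contradicts mass conservation at once, is excluded by unique continuation from spatial infinity.

Section~\ref{sec_not} contains the notation and the local theory. Minimal solutions are constructed in Section~\ref{sec_min}, and the two cases are excluded in Sections~\ref{sec_bdd} and~\ref{sec_self}. The main theorem is stated and proved in Section~\ref{sec_main}.

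\section{Notation and preliminaries}\label{sec_not}

From now on $d=4$. We write $\|\cdot\|_p$ for the norm of $L^p(\R^4)$, $L^pL^q$ for $L^p_tL^q_x$, and $\dot H^1=\{f\in L^4:\nabla f\in L^2\}$. Further, $B_R=B(0,R)$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Repeated coordinate indices are summed.

We fix a smooth, radial, non-increasing cut-off $\chi$ with $\chi=1$ on $B_1$ and $\chi=0$ outside $B_2$. The letters $M,N$ denote dyadic numbers. The multiplier with symbol $\chi(\xi/N)$ is $P_{\leq N}$, and $P_N=P_{\leq N}-P_{\leq N/2}$. We abbreviate $f_N=P_Nf$, and similarly $f_{\leq N}$, $f_{>N}$. The projection onto gradient fields is $\Pi=\nabla\Delta^{-1}\dv$. We use the refined Sobolev inequalities \cite{GMO}
\begin{equation}\label{gmo}
\|f\|_3^3\lesssim\|\nabla f\|_2^2\,\sup_NN^{-2}\|f_N\|_\infty,\qquad
\|f\|_4^2\lesssim\|\nabla f\|_2\,\sup_NN^{-1}\|f_N\|_\infty.
\end{equation}

We recall some estimates for the Schr\"odinger group, see \cite{KT,KVc}. If $(i\partial_t+\Delta)w=F$, then
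\begin{equation}\label{strichartz}
\|w\|_{L^\infty L^2\cap L^3L^3\cap L^2L^4}\lesssim\|w(t_0)\|_2+\|F\|_{L^1L^2+L^2L^{4/3}}.
\end{equation}
For $2\leq q\leq\infty$, $M\leq N$ and compact $\Omega\subset\R^{1+4}$, the dispersive, bilinear and local smoothing estimates are
\begin{align}
\label{disp}
\|e^{it\Delta}\Pi f_N\|_q&\lesssim\min\{N^2,|t|^{-1}\}^{2-4/q}\|f_N\|_{q'},\\
\label{bilinear}
\big\||e^{it\Delta}f_M||e^{it\Delta}g_N|\big\|_{L^2L^2}&\lesssim M^{3/2}N^{-1/2}\|f_M\|_2\|g_N\|_2,\\
\label{smoothing}
\|e^{it\Delta}f_{>N}\|_{L^2(\Omega)}&\lesssim_\Omega N^{-1/2}\|f\|_2.
\end{align}

\begin{lemma}\label{lem_kernel}
Let $\sigma$ be supported in $\{|\xi|\leq2N\}$ with $|\partial^\alpha\sigma(\xi)|\lesssim_\alpha|\xi|^{-|\alpha|}$. Then the kernel $K(t,x)$ of $e^{it\Delta}\sigma(D)$ satisfies
$$
|K(t,x)|\lesssim\min\{N^4,t^{-2}\},\qquad\text{and}\qquad|K(t,x)|\lesssim|x|^{-4}\quad\text{if }|x|\geq8N|t|.
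$$
In particular, $|K(t,x)|\lesssim_N(1+|t|+|x|)^{-2}$.
\end{lemma}
\begin{proof}
The dyadic pieces obey $|K_M|\lesssim\min\{M^4,t^{-2}\}$. Except for the boundedly many $M$ with $M|t|/2\leq|x|\leq8M|t|$, the phase is non-stationary and $|K_M|\lesssim M^4(1+M|x|+M^2|t|)^{-5}$. If $|x|\geq8N|t|$, the latter bound holds for all $M$. Summation over $M\leq2N$ gives the claim.
\end{proof}

\subsection{Weak solution}
By \emph{finite energy data} we mean $u_0:\R^4\to\Sp^1$ with $\nabla u_0\in\dot H^1$, and $u_1\in L^2$ with $u_1\in T_{u_0}\Sp^1$ a.e. We write $z\wedge z'=\im(\bar zz')$.

\begin{definition}\label{def_weak}
Let $I$ be an interval containing $0$. A map $u:I\times\R^4\to\Sp^1$ is a {\em weak solution} of \eqref{biwave} if
\begin{enumerate}
\item[(i)] $(\nabla u,\partial_tu):I\to\dot H^1\times L^2$ is weakly continuous and $u$ attains the initial data,
\item[(ii)] $E(u(t))\leq E(u(0))$ for all $t\in I$,
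\item[(iii)] $\partial_t(u\wedge\partial_tu)+\Delta(u\wedge\Delta u)-2\dv(\nabla u\wedge\Delta u)=0$ in the sense of distributions.
\end{enumerate}
\end{definition}

Condition (iii) is the divergence form of $u\wedge(\partial_t^2u+\Delta^2u)=0$, as in \cite{HLS,BH}. All first derivatives of $u$ are parallel to $iu$, so $u\wedge\nabla_{t,x}u$ is curl-free. Hence $u=e^{i\theta}$ with $\nabla_{t,x}\theta=u\wedge\nabla_{t,x}u$, and (iii) is equivalent to \eqref{plate}. We set
$$
v=\nabla\theta,\qquad\psi=\nabla\theta-i\nabla\Delta^{-1}\partial_t\theta,\qquad G=G(\psi)=2|v|^2v.
$$
Then $v=\re\psi$ and $\dv\psi=\Delta\theta-i\partial_t\theta$. The function $\psi$ takes values in
$$
\cH=\{f\in\dot H^1(\R^4;\C^4):\Pi f=f\},\qquad\|f\|_{\cH}=\|\nabla f\|_2=\|\dv f\|_2,
$$
and \eqref{plate} and the energy take the form
\begin{equation}\label{nls}
i\partial_t\psi+\Delta\psi=\Pi G(\psi),\qquad E(\psi)=\tfrac12\|\psi\|_{\cH}^2+\tfrac12\|\re\psi\|_4^4.
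\end{equation}
The norm and the energy are invariant under the symmetries $g_{x_0,\mu}f(x)=\mu^{-1}f((x-x_0)/\mu)$. If $\psi$ solves \eqref{nls}, then so do $g_{x_0,\mu}\psi(t/\mu^2)$ and $\bar\psi(-t)$.

\subsection{Local theory}
For a time interval $J$ let $S(J)=L^3(J;L^{12})$, and let $X(J)\subset S(J)$ be the space with norm $\|\nabla\psi\|_{L^3(J;L^3)}$. By H\"older's inequality
\begin{equation}\label{trilinear}
\mathcal T(f_1,f_2,f_3):=\big\||\nabla f_1||f_2||f_3|\big\|_{L^1L^2}\leq\|f_1\|_X\|f_2\|_S\|f_3\|_S.
\end{equation}
A \emph{solution} of \eqref{nls} on $I$ is understood to belong to $C(I;\cH)$ and to $X(J)$ for all compact $J\subset I$.

\begin{lemma}\label{lem_local}
{\rm i)} Every $\psi_0\in\cH$ generates a unique maximal solution $\psi$ on an open interval $I$. It conserves the energy. If $\nabla\psi_0\in H^k$, then $\nabla\psi\in C(I;H^k)$. For small data, $I=\R$ and $\|\psi\|_{X(\R)}\lesssim\|\psi_0\|_{\cH}$.

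{\rm ii)} If $\psi\in X([0,\sup I))$, then $\sup I=\infty$ and $e^{-it\Delta}\psi(t)$ converges in $\cH$ as $t\to\infty$. Every $\phi\in\cH$ is such a limit for a solution of energy $\frac12\|\phi\|_{\cH}^2$ defined near $+\infty$. The same holds backward in time.

{\rm iii)} Let $0\in J$, $\tilde\psi\in C(J;\cH)$ and $\|\tilde\psi\|_{X(J)}\leq B$. Suppose that
$$
\|\tilde\psi(0)-\psi_0\|_{\cH}+\|(i\partial_t+\Delta)\tilde\psi-\Pi G(\tilde\psi)\|_{L^1(J;\cH)}\leq\varepsilon\leq\varepsilon_0(B).
$$
Then $J\subset I$ and $\|\psi-\tilde\psi\|_{X(J)\cap L^\infty(J;\cH)}\leq C(B)\varepsilon$.
\end{lemma}
\begin{proof}
The proof is the same as for the cubic Schr\"odinger equation \cite{KVc}, since it uses no structure of the cubic term. By \eqref{strichartz} and \eqref{trilinear}, the Duhamel map is a contraction in $X$ on every interval on which the free or approximate solution is small in $X$. An interval with finite $X$-norm splits into finitely many of these. Higher regularity follows from $\|\nabla^kG\|_{L^1L^2}\lesssim\|\nabla^kv\|_{L^3L^3}\|v\|_S^2$, and energy conservation by approximation with smooth data.
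\end{proof}

\section{Minimal solutions}\label{sec_min}

Let $E_c\in(0,\infty]$ be the supremum of all $E$ such that the solutions of energy at most $E$ are uniformly bounded in $X$. Our goal is $E_c=\infty$. In Sections~\ref{sec_min}--\ref{sec_self} we assume that $E_c<\infty$. The first lemma adapts the compactness argument of \cite{KM,KV}.

\begin{lemma}\label{lem_ps}
Let $\psi_n$ be maximal solutions with $\limsup E(\psi_n)\leq E_c$. Suppose that their $X$-norms on $\{t\geq0\}$ and on $\{t\leq0\}$, which may be infinite, both tend to $\infty$. Then, up to a subsequence and symmetries, $\psi_n(0)$ converges in $\cH$ to a limit of energy $E_c$.
\end{lemma}
\begin{proof}
i) The map $|\nabla|^{-1}\dv$ identifies $\cH$ with $\dot H^1(\R^4;\C)$ and commutes with the symmetries and with $e^{it\Delta}$. Hence Keraani's profile decomposition \cite{Ker,KVc} applies. Along a subsequence there are $J^*\leq\infty$ nonzero profiles $\phi^j$, symmetries $g_n^j$ with parameters $x_n^j,\mu_n^j$, and times $t_n^j$, either identically $0$ or tending to $\pm\infty$, such that
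\begin{gather}
\nonumber
\psi_n(0)=\sum_{j\leq J}g_n^je^{it_n^j\Delta}\phi^j+w_n^J,\qquad
\|\psi_n(0)\|_{\cH}^2=\sum_{j\leq J}\|\phi^j\|_{\cH}^2+\|w_n^J\|_{\cH}^2+o(1),\\
\label{remainder}
e^{-it_n^j\Delta}(g_n^j)^{-1}\psi_n(0)\rightharpoonup\phi^j,\qquad
\lim_{J\to J^*}\limsup_{n}\|e^{it\Delta}w_n^J\|_{S(\R)}=0,\\
\label{orth}
\frac{\mu_n^j}{\mu_n^k}+\frac{\mu_n^k}{\mu_n^j}
+\frac{|x_n^j-x_n^k|^2+|t_n^j(\mu_n^j)^2-t_n^k(\mu_n^k)^2|}{\mu_n^j\mu_n^k}\to\infty\quad(j\neq k).
\end{gather}
(The smallness of the remainder is usually stated in $L^6L^6$. Interpolation with the Strichartz bound in $L^{5/2}L^{20}$ gives it in $S$.) Let $E_j=E(\phi^j)$ if $t_n^j\equiv0$, and $E_j=\frac12\|\phi^j\|_{\cH}^2$ otherwise. We apply the Brezis--Lieb lemma to $\|\re\psi_n(0)\|_4^4$, successively for the profiles with $t_n^j\equiv0$, and obtain
\begin{equation}\label{decouple}
\sum_{j\leq J}E_j+\tfrac12\limsup_n\|w_n^J\|_{\cH}^2\leq E_c.
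\end{equation}

ii) Suppose that $E_j<E_c$ for all $j$. Let $U^j$ be the solution with $U^j(t_n^j)-e^{it_n^j\Delta}\phi^j\to0$ in $\cH$. It has energy $E_j$ and thus lies in $X(\R)$. By \eqref{decouple} and the small data bound, $\sum_j\|U^j\|_X^3<\infty$. We set
$$
U_n^j(t)=g_n^jU^j\big(t_n^j+t/(\mu_n^j)^2\big),\qquad W_n^J=e^{it\Delta}w_n^J,\qquad\tilde\psi_n^J=\sum_{j\leq J}U_n^j+W_n^J.
$$
By \eqref{orth} and the density of $C_c^\infty(\R^{1+4})$ in $X$, we have $\|\sum_jU_n^j\|_X^3\to\sum_j\|U^j\|_X^3$ for every finite index set. So $\limsup_n\|\tilde\psi_n^J\|_X$ is bounded independently of $J$. Moreover, $\tilde\psi_n^J(0)-\psi_n(0)\to0$.

We claim that $\sum_{j\leq J}G(U_n^j)-G(\tilde\psi_n^J)$ tends to $0$ in $L^1\dot H^1$ as $n\to\infty$ and then $J\to J^*$. By \eqref{trilinear}, the profiles with $j>J_0$ contribute arbitrarily little for large $J_0$, uniformly in $J$. There remain finitely many terms $\mathcal T(f_1,f_2,f_3)$ with entries among $U_n^1,\dots,U_n^{J_0},W_n^J$, not all equal to the same $U_n^j$. Terms containing two different profiles tend to zero by \eqref{orth} and density. Terms with $f_2=W_n^J$ or $f_3=W_n^J$ are small by \eqref{remainder}. In $\mathcal T(W_n^J,U_n^j,U_n^j)$ we undo the symmetry and approximate $U^j$ by a test function. By \eqref{smoothing} and Bernstein's inequality this term is then $O(N\|W_n^J\|_S+N^{-1/2})$ for every $N$. The claim follows. Now Lemma~\ref{lem_local}~iii) bounds $\psi_n$ in $X(\R)$, a contradiction.

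iii) Hence some $E_j$ equals $E_c$. By \eqref{decouple} there is only one profile, and $w_n^1\to0$ in $\cH$. If $t_n^1\to\pm\infty$, then $e^{it\Delta}\psi_n(0)\to0$ in $X(\{\pm t\geq0\})$, and Lemma~\ref{lem_local}~iii) bounds $\psi_n$ on this half-line. Therefore $t_n^1\equiv0$.
\end{proof}

Let $\cK$ be the set of data of energy $E_c$ whose maximal solution has infinite $X$-norm in both time directions. We call these solutions \emph{minimal}. By Lemmas~\ref{lem_local} and~\ref{lem_ps}, $\cK$ is nonempty, closed, invariant under the flow, and sequentially compact modulo symmetries.

For $f\in\cH\setminus\{0\}$ we define the scale $\lambda(f)>0$ by $\|e^{\lambda(f)^2\Delta}f\|_{\cH}=\frac12\|f\|_{\cH}$. It is continuous in $f$, and $\lambda(g_{x,\mu}f)=\mu\lambda(f)$. Let $\cK_0$ consist of all $f\in\cK$ with $\lambda(f)=1$ for which $x\mapsto\int_{B(x,1)}|\nabla f|^2$ is maximal at $x=0$. These conditions fix the symmetries up to a bounded set, so $\cK_0$ is compact. Every minimal solution satisfies
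$$
\psi(t)\in g_{x(t),\lambda(t)}\cK_0,\qquad\lambda(t)=\lambda(\psi(t)),
$$
with suitable $x(t)\in\R^4$. For small $\delta>0$, the flow is defined on $[-\delta,\delta]\times\cK_0$ and has compact image in $\cH\setminus\{0\}$. By scaling,
\begin{equation}\label{constancy}
|s-t|\leq\delta\lambda(t)^2\quad\Longrightarrow\quad s\in I,\quad\tfrac12\leq\frac{\lambda(s)}{\lambda(t)}\leq2,\quad|x(s)-x(t)|\lesssim\lambda(t),
\end{equation}
and the $X$-norm of $\psi$ on this time interval is $O(1)$.

The next lemma is a variant of the reductions in \cite{KTV,KV}.

\begin{lemma}\label{lem_cases}
There is a minimal solution with one of the following properties:
\begin{enumerate}
\item[(B)] $\sup_{t\in I}\lambda(t)<\infty$;
\item[(S)] $I=(0,\infty)$, and $\{\sqrt t\,\psi(t,\sqrt t\,\cdot):t>0\}$ is precompact in $\cH$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that (B) never occurs. Then every solution starting in $\cK_0$ reaches a scale larger than $2$. By continuous dependence, compactness and scaling, there is $C$ with the following property. For every minimal solution and $t\in I$ there is $t'\in I$ such that $\lambda(t')\geq2\lambda(t)$, $|t'-t|\leq C\lambda(t)^2$, and $C^{-1}\leq\lambda(s)/\lambda(t)\leq C$ for $s$ between $t$ and $t'$.

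We iterate this from $t_0=0$ and denote by $J_n$ the interval between $t_n$ and $t_{n+1}$. Summing a geometric series gives $|t|\lesssim\lambda(t)^2$ on $J_n$. For large $n$ we have $\lambda>2\lambda(0)$ on $J_n$, hence $|t|>\delta\lambda(t)^2$ by \eqref{constancy}. These intervals avoid $0$, consecutive ones meet, and $|t_n|\to\infty$. So they cover a half-line. After a time reversal, $\lambda(t)\sim\sqrt t$ for all large $t$.

The solutions $\sqrt n\,\psi(nt,x(n)+\sqrt n\,x)$ converge at $t=1$, along a subsequence, to an element of $\cK$. By continuous dependence, the limiting solution has $\lambda(t)\sim\sqrt t$ at all positive times of its lifespan. By \eqref{constancy} its lifespan is $(0,\infty)$, and $|x(s)-x(t)|\lesssim\sqrt t$ for $t/2\leq s\leq t$. Thus $x(0+)$ exists and $|x(t)-x(0+)|\lesssim\sqrt t$. A translation gives (S).
\end{proof}

We extend $\psi$ and $G$ by zero outside $I$. As in \cite{KTV,KV}, minimal solutions do not radiate.

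\begin{lemma}\label{lem_duhamel}
A minimal solution satisfies, with integrals converging weakly in $\cH$,
\begin{equation}\label{duhamel}
\psi(t)=i\int_t^\infty e^{i(t-s)\Delta}\Pi G(s)\dd s=-i\int_{-\infty}^te^{i(t-s)\Delta}\Pi G(s)\dd s.
\end{equation}
Moreover, $\psi(t)\rightharpoonup0$ as $t$ tends to a finite endpoint of $I$.
\end{lemma}
\begin{proof}
It suffices to show that $e^{-it_n\Delta}\psi(t_n)\rightharpoonup0$ whenever $t_n$ tends to an endpoint of $I$. At a finite endpoint, $\lambda(t_n)\to0$ by \eqref{constancy}. At an infinite endpoint we may assume that $\lambda(t_n)\to\infty$ or $|t_n|/\lambda(t_n)^2\to\infty$. If the scale tends to $0$ or $\infty$, then $P_N\psi(t_n)\to0$ for each $N$, since $\cK_0$ is compact. In the remaining case, compactness and dispersion give $\|e^{-it_n\Delta}\psi(t_n)\|_4\to0$.
\end{proof}

In the next two sections, constants may depend on the minimal solution. We record a consequence of \eqref{duhamel}. Given $N$, write $v_{\rm lo}=v_{\leq N/16}$ and $v_{\rm hi}=v-v_{\rm lo}$. Then $P_NG(v_{\rm lo})=0$, so that
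\begin{equation}\label{para}
\|P_NG\|_p\lesssim\big\||v_{\rm hi}||v_{\rm lo}|^2+|v_{\rm hi}|^3\big\|_p,\qquad1\leq p\leq\infty.
\end{equation}
For $q>4$ the factor in \eqref{disp} is integrable in time. Hence
\begin{equation}\label{basic}
\|\psi_N(t)\|_q\lesssim N^{2-8/q}\sup_{s\geq t}\big\||v_{\rm hi}(s)||v_{\rm lo}(s)|^2+|v_{\rm hi}(s)|^3\big\|_{q'}.
\end{equation}

\section{The case of bounded scale}\label{sec_bdd}

Let $\psi$ be a minimal solution with property (B). Its lifespan may be bounded or unbounded. For the cubic Schr\"odinger equation, the following bound is due to Dodson \cite{Dod}.

\begin{lemma}\label{lem_l3}
We have $\sup_t\|\psi(t)\|_3<\infty$. In particular, $G\in L^\infty L^1$.
\end{lemma}
\begin{proof}
Bernstein's inequality gives $\|\psi_N\|_\infty\lesssim N$. Thus $b_\varepsilon=\sup_{t,N}\|\psi_N(t)\|_\infty/(N^2+\varepsilon N)$ is finite for $\varepsilon>0$. Let $0<\eta<1$. By (B) and compactness there is $N_0$ with $\sup_t\|\psi_{\leq N_0}(t)\|_{\cH}\leq\eta$. For $N\leq N_0$, the inequalities \eqref{gmo} yield
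\begin{align*}
\|v_{\rm hi}\|_2\|v_{\rm lo}\|_4^2&\lesssim N^{-1}\eta\,b_\varepsilon(N+\varepsilon),\\
\|v_{\rm hi}\|_3^3\lesssim\|v_{>N_0}\|_3^3+\|v_{\leq N_0}-v_{\rm lo}\|_3^3&\lesssim N_0^{-1}+\eta^2b_\varepsilon(1+\varepsilon/N).
\end{align*}
By \eqref{basic} with $q=\infty$, we get $\|\psi_N\|_\infty\lesssim(N_0^{-1}+\eta b_\varepsilon)(N^2+\varepsilon N)$. For $N>N_0$ this holds by Bernstein's inequality. For small $\eta$ we conclude that $b_\varepsilon\lesssim N_0^{-1}$ uniformly in $\varepsilon$. Hence $\|\psi_N\|_\infty\lesssim N^2$, and \eqref{gmo} gives the claim.
\end{proof}

For $z=(t_0,x_0)\in\R^{1+4}$ and an integer $k\geq0$, let $D_k(z)=\{|t-t_0|\leq2^k,\ |x-x_0|\leq2^k\}$. We measure the solution by the quadratic, cubic and quartic time averages
$$
m_k(z)=2^{-k}\iint_{D_k(z)}|v|^2,\qquad c_k(z)=2^{-k}\iint_{D_k(z)}|v|^3,\qquad q_k(z)=2^{-k}\iint_{D_k(z)}|v|^4.
$$
Note that $c_k+q_k\lesssim1$. The next three lemmas bound $c$ by $q$, then $m$ by $c$, and finally $q$ by $m$. All constants are independent of $z$, and in the proofs we take $z=0$.

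\begin{lemma}\label{lem_cubic}
For all $z$ and $k$ we have $c_k(z)\lesssim q_{k+1}(z)^{3/4}+2^{-k/24}$.
\end{lemma}
\begin{proof}
i) For a measurable set $D\subset\R^{1+4}$ we define
$$
U(t)=i\int_t^\infty e^{i(t-s)\Delta}P_N\Pi(1_DG)(s)\dd s,\qquad\gamma(s)=\|1_DG(s)\|_{8/7},\qquad
\Gamma(t)^2=\sup_{T>0}\frac1T\int_t^{t+T}\gamma^2.
$$
By interpolation and Lemma~\ref{lem_l3}, $\gamma^{8/3}\lesssim\|v\|_3^4\|1_Dv\|_4^4\lesssim\|1_Dv\|_4^4$. The maximal theorem in $L^{4/3}(\R)$ gives
\begin{equation}\label{maximal}
\Gamma\lesssim1,\qquad\int_\R\Gamma^{8/3}\dd t\lesssim\iint_D|v|^4.
\end{equation}
We split $U=U_1+U_2$ at $s=t+T$. Expanding the square and using \eqref{disp} with $q=8$, we find
\begin{align*}
\|U_1\|_2^2&\lesssim\int_t^{t+T}\!\!\int_t^{t+T}\min\{N^3,|s-s'|^{-3/2}\}\gamma(s)\gamma(s')\dd s\dd s'\lesssim NT\,\Gamma(t)^2,\\
\|U_2\|_8&\lesssim\int_T^\infty s^{-3/2}\gamma(t+s)\dd s\lesssim T^{-1/2}\Gamma(t).
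\end{align*}
Chebyshev's inequality with $T=N^{-1/5}(\Gamma/\mu)^{6/5}$ gives $|\{|U(t)|>\mu\}|\lesssim N^{4/5}(\Gamma/\mu)^{16/5}$ for every $\mu>0$.

Suppose now that $|\psi_N(t)-U(t)|\leq\varepsilon$ on a set $\Omega\subset\R^4$. We split $\Omega$ according to whether $|\psi_N|$ exceeds $\mu=2\varepsilon+N^{7/3}\Gamma^{8/3}$, and use $\|\psi_N\|_2\lesssim N^{-1}$. This gives
\begin{equation}\label{levelset}
\int_\Omega|\psi_N(t)|^3\lesssim\mu N^{-2}+\mu^{-1/5}N^{4/5}\Gamma^{16/5}\lesssim\varepsilon N^{-2}+N^{1/3}\Gamma(t)^{8/3}.
\end{equation}

ii) For $D=\R^{1+4}$ we may take $\varepsilon=0$ by \eqref{duhamel}. Together with Bernstein's inequality, this yields
\begin{equation}\label{globall3}
\|\psi_N(t)\|_3\lesssim\min\{N^{1/9},N^{-1/3}\}.
\end{equation}
Next let $R=2^k$, which we may assume to be large. Let $D=D_{k+1}$, $R^{-1/8}\leq N\leq R^{1/8}$ and $(t,x)\in D_k$. A point $(s,y)\notin D$ satisfies $|s-t|\geq R^{1/2}$, or else $|x-y|\geq R\geq8N|s-t|$. Lemmas~\ref{lem_kernel} and~\ref{lem_l3} therefore give $|\psi_N-U|\lesssim R^{-1/2}$ on $D_k$. By \eqref{maximal} and \eqref{levelset},
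$$
\frac1R\iint_{D_k}|\psi_N|^3\lesssim R^{-1/2}N^{-2}+N^{1/3}q_{k+1}.
$$
We combine this with \eqref{globall3}, which also covers the remaining frequencies, and obtain
$$
c_k^{1/3}\lesssim\sum_N\min\{N^{1/9}q_{k+1}^{1/3},N^{-1/3}\}+R^{-1/72}\lesssim q_{k+1}^{1/4}+R^{-1/72}.\qedhere
$$
\end{proof}

To bound the mass we pair the two formulas in \eqref{duhamel}. This double Duhamel argument goes back to \cite{CKSTT}, and localized versions appear in \cite{KV3,Dod}. The additional average in time turns the logarithmically divergent interaction into a quantity of Morawetz type, namely
$$
\mathcal C(L)=\sup_z\sum_{j=0}^Lc_j(z).
$$

\begin{lemma}\label{lem_mass}
For all $t$, $x_0$ and $R\geq2$ we have
\begin{equation}\label{logmass}
\int_{B(x_0,R)}|v(t)|^2\dd x\lesssim\log R.
\end{equation}
Moreover, if $N\geq1$, $2^n=128N$ and $k\geq1$, then
\begin{equation}\label{avmass}
m_k(z)\leq CN^{-2}+C_N\Big(c_{k+n}(z)\,\mathcal C(k+n)+\sum_{j=k}^{3k+n}c_j(z)^2+2^{-k}\Big),
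\end{equation}
where $C$ does not depend on $N$.
\end{lemma}
\begin{proof}
i) Since $\|v_{>N}\|_2\lesssim N^{-1}$, it suffices to estimate $\psi_{\leq N}$. Let $R=2^k$, $|t|\leq R$, $\chi_R=\chi(\cdot/R)$ and $\sigma(D)=P_{\leq N}\Pi$. We restrict the source to the truncated cone
$$
\Lambda=\{(s,y):|s|\leq R^3,\ |y|\leq20N(R+|s|)\}
$$
and set
$$
F_\pm=i\int_t^{\pm\infty}e^{i(t-s)\Delta}\sigma(D)(1_\Lambda G)(s)\dd s.
$$
By \eqref{duhamel} and Lemmas~\ref{lem_kernel} and~\ref{lem_l3}, on $B_{2R}$ we have
$$
|\psi_{\leq N}(t)-F_\pm|\lesssim\int_{|s|>R^3}\frac{\mathrm ds}{s^2}+\int_\R\frac{\mathrm ds}{(R+|s|)^4}\lesssim R^{-3}.
$$
In a Hilbert space, $\|f\|^2\lesssim|\langle f_-,f_+\rangle|+\|f-f_-\|^2+\|f-f_+\|^2$. Hence
\begin{equation}\label{pairing}
\|\chi_R\psi_{\leq N}(t)\|_2^2\lesssim|\langle\chi_RF_-,\chi_RF_+\rangle|+R^{-2}.
\end{equation}

ii) Let $z_j=(t_j,x_j)$ with $t_1<t<t_2$. We claim that the kernel of
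$$
\sigma(D)e^{i(t_2-t)\Delta}\chi_R^2e^{i(t-t_1)\Delta}\sigma(D)
$$
at $(x_2,x_1)$ is bounded by $C_N\langle z_2-z_1\rangle^{-2}$. The Fourier transform of $\chi_R^2$ is bounded in $L^1$, so we may replace $\chi_R^2$ by $e^{ix\cdot\eta}$. Only $|\eta|\leq4N$ contributes. Up to a constant, the modulus of the kernel is then
$$
\Big|\int\sigma(\xi+\eta)\sigma(\xi)\,e^{i(x_2-x_1-2(t_2-t)\eta)\cdot\xi-i(t_2-t_1)|\xi|^2}\dd\xi\Big|.
$$
We split the symbol by means of $\chi(4(\xi+\eta)/|\eta|)$. The piece away from $-\eta$ satisfies the hypotheses of Lemma~\ref{lem_kernel} uniformly in $\eta$. So does the other piece, after a translation by $\eta$. In both cases the spatial argument of the kernel differs from $x_2-x_1$ by $O(N|t_2-t_1|)$. This proves the claim, and therefore
\begin{equation}\label{double}
|\langle\chi_RF_-,\chi_RF_+\rangle|\lesssim_N\int_\Lambda\int_\Lambda1_{\{t_1<t<t_2\}}\frac{|v(z_1)|^3|v(z_2)|^3}{\langle z_2-z_1\rangle^2}\dd z_1\dd z_2.
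\end{equation}
By Lemma~\ref{lem_l3}, the right-hand side is $O\big(\int_0^{2R^3}\!\int_0^{2R^3}(1+s+s')^{-2}\dd s\dd s'\big)=O(\log R)$. With $N=1$ this gives \eqref{logmass}.

iii) We average \eqref{double} over $|t|\leq R$. Consider first the pairs with $|t_1|,|t_2|\leq2R$. Then $z_1\in D_{k+n}$ and $z_2\in D_{k+n}(z_1)$, and the average of the indicator function is at most $|t_2-t_1|/R$. These pairs contribute at most
$$
\frac1R\int_{D_{k+n}}|v(z_1)|^3\int_{D_{k+n}(z_1)}\frac{|v(z_2)|^3}{\langle z_2-z_1\rangle}\dd z_2\dd z_1\lesssim_Nc_{k+n}\,\mathcal C(k+n).
$$
All other pairs satisfy $2^j<\max\{|t_1|,|t_2|\}\leq2^{j+1}$ for some $k<j<3k$. Then $t_2-t_1\geq2^{j-1}$ and $z_1,z_2\in D_{j+n}$, so they contribute at most $C_Nc_{j+n}^2$. In view of \eqref{pairing}, this proves \eqref{avmass}.
\end{proof}

By Lemma~\ref{lem_l3} and Sobolev's inequality, we can choose the additive constant in $\theta$ such that $\sup_t\|\theta(t)\|_{12}<\infty$. The same constant works for all $t$, because $\theta(t)-\theta(s)\in L^2$. We need the Hardy inequality
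\begin{equation}\label{hardy}
\int\frac{\theta^2\dd x}{|x|^2(\rho+|x|)^\beta}\lesssim_\beta\int\frac{|\nabla\theta|^2\dd x}{(\rho+|x|)^\beta},\qquad\rho>0,\quad0\leq\beta<2.
\end{equation}
To see it, test $\dv\big(x|x|^{-2}(\rho+|x|)^{-\beta}\big)\geq(2-\beta)|x|^{-2}(\rho+|x|)^{-\beta}$ with the integrable function $(|\theta|-\varepsilon)_+^2$ and let $\varepsilon\to0$.

In dimension four, the Morawetz identity for the plate operator contains terms without a sign. We make them integrable by letting the weight spread in time. Time-dependent Morawetz weights were used for low-dimensional problems by Nakanishi \cite{Nak}. We abbreviate
$$
\tilde m_k(z)=\sum_{j\geq k}2^{-(j-k)/2}m_j(z),
$$
which is finite since $m_j\lesssim j+1$ by \eqref{logmass}.

\begin{lemma}\label{lem_morawetz}
For all $z=(t_0,x_0)$ and all integers $k>l\geq0$, $h\geq0$ we have
\begin{equation}\label{morawetz}
\iint_{D_{k-1}(z)}\frac{|v|^4\dd x\dd t}{(2^l+|t-t_0|+|x-x_0|^2)^{1/2}}
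\lesssim2^{-h}+\big(2^h\tilde m_{k+h}(z)\big)^{1/2}+2^{-l/2}\tilde m_l(z)+(l+1)2^{-l}.
\end{equation}
\end{lemma}
\begin{proof}
i) Let $R=2^{k+h}$, $|t|\leq2^k$ and $\ell=(2^l+|t|)^{1/2}$, so that $\ell\leq R$. We define
$$
a=(\ell^2+|x|^2)^{1/2},\qquad A=\chi_Ra,\qquad\kappa=\chi_R\frac{\ell^2}{4a^3},\qquad b=\tfrac12\Delta A-\kappa,
$$
$$
\cM(t)=-\int\partial_t\theta\,(\nabla A\cdot\nabla\theta+b\theta)\dd x.
$$
The weights satisfy $|\nabla^jA|\lesssim a^{1-j}$, $|\nabla^j\kappa|\lesssim a^{-1-j}$, $|\partial_t\nabla A|\lesssim a^{-2}$ and $|\partial_tb|\lesssim a^{-3}$. We denote spatial derivatives by subscripts. Integration by parts gives
\begin{align*}
\int\Delta^2\theta\,(A_j\theta_j+\tfrac12\Delta A\,\theta)
&=\int2A_{jp}\theta_{ij}\theta_{ip}-\Delta A_{jp}\theta_j\theta_p-\tfrac12\Delta^2A|v|^2+\tfrac14\Delta^3A\,\theta^2,\\
\int\Delta^2\theta\,\kappa\theta&=\int\kappa|\Delta\theta|^2-2\kappa_{jp}\theta_j\theta_p+\tfrac12\Delta^2\kappa\,\theta^2,\\
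-\int\dv G\,(A_j\theta_j+b\theta)&=\int2|v|^2A_{jp}\theta_j\theta_p+\tfrac12(\Delta A-4\kappa)|v|^4+\theta\,G\cdot\nabla b.
\end{align*}
Hence \eqref{plate} implies
\begin{equation}\label{identity}
\cM'(t)=\int2A_{jp}\theta_{ij}\theta_{ip}+\kappa\big(|\partial_t\theta|^2-|\Delta\theta|^2\big)+2|v|^2A_{jp}\theta_j\theta_p+\tfrac12(\Delta A-4\kappa)|v|^4\dd x+\mathcal R(t),
\end{equation}
where
$$
|\mathcal R|\lesssim\int_{B_{2R}}\frac{|v|^2}{a^3}+\frac{\theta^2}{a^5}+\frac{|\theta||v|^3}{a^2}+|\partial_t\theta|\Big(\frac{|v|}{a^2}+\frac{|\theta|}{a^3}\Big)\dd x.
$$
On compact subintervals of $I$ this is justified by mollification in $x$, since $\dv G\in L^1L^2$ there.

ii) On $B_R$ we have $\nabla^2A\geq\ell^2a^{-3}\mathrm{Id}$ and $\Delta A-4\kappa=3/a$. Since $|\Delta\theta|^2\leq4|\nabla^2\theta|^2$, the integrand in \eqref{identity} is at least $\frac14\ell^2a^{-3}|\partial_t\theta|^2+\frac32a^{-1}|v|^4$ there. Its integral over $B_{2R}\setminus B_R$ is $O(1/R)$ by energy conservation. In $\mathcal R$ we use Young's inequality against the two positive terms, together with
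$$
\int\frac{\theta^2|v|^2}{a^3}\leq\|v\|_4^2\|a^{-3/2}\theta\|_4^2\lesssim\|\nabla(a^{-3/2}\theta)\|_2^2\lesssim\int\frac{|v|^2}{a^3}+\frac{\theta^2}{a^5}.
$$
Up to $O(1/R)$, what is left of $\mathcal R$ is bounded by $C\ell^{-2}\int(a^{-1}|v|^2+a^{-3}\theta^2)$. By \eqref{hardy} with $\beta=1$ we arrive at
\begin{equation}\label{diffineq}
\cM'(t)\geq\int_{B_R}\frac{|v|^4}a\dd x-\frac CR-\frac C{\ell^2}\int\frac{|v|^2}a\dd x.
\end{equation}
At times with $2^j\leq\ell^2<2^{j+1}$ we have $|t|\leq2^{j+1}$, and \eqref{logmass} gives
$$
\int\frac{|v|^2}a\dd x\lesssim2^{-j/2}\int_{B_{2^{j+1}}}|v|^2\dd x+(j+1)2^{-j}.
$$
We sum over $j\geq l$. The time integral of the last term in \eqref{diffineq} is then bounded by the last two terms in \eqref{morawetz}.

iii) By \eqref{hardy} with $\beta=3/2$,
$$
|\cM(t)|^2\lesssim\int_{B_{2R}}|v|^2+\frac{\theta^2}{|x|^2}\dd x\lesssim\int\frac{|v|^2\dd x}{(1+|x|/R)^{3/2}}.
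$$
Thus $\int_{|t|\leq2^k}|\cM|^2\dd t\lesssim R\,\tilde m_{k+h}$, where $\cM=0$ outside $I$. We can therefore choose $t_\pm$ with $2^{k-1}\leq\pm t_\pm\leq2^k$ and $|\cM(t_\pm)|^2\lesssim2^h\tilde m_{k+h}$. At a finite endpoint of $I$, Lemma~\ref{lem_duhamel} and Rellich's theorem give $\theta(t)\to0$ in $H^1_{\rm loc}$, hence $\cM(t)\to0$. Integration of \eqref{diffineq} over $[t_-,t_+]\cap I$ proves \eqref{morawetz}.
\end{proof}

We now combine the three estimates.

\begin{theorem}[Liouville theorem]\label{thm_liouville}
No minimal solution has property {\rm(B)}.
\end{theorem}
\begin{proof}
i) Let $L\geq n$, with $N$ and $n$ as in Lemma~\ref{lem_mass}. Since $m_j\lesssim j+1$, the mean of $\tilde m_k$ over $L<k\leq2L$ is $O\big(L^{-1}\sum_{L<k\leq3L}m_k+2^{-L/2}\big)$. Hence \eqref{avmass} gives
\begin{equation}\label{goodscale}
\min_{L<k\leq2L}\tilde m_k(z)\leq CN^{-2}+C_N\Big(\frac{\mathcal C(4L)^2}L+\sum_{j=L}^{10L}c_j(z)^2+2^{-L/2}\Big).
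\end{equation}
We set $\mathcal Q(L)=1+\sup_z\sum_{k=0}^Lq_k(z)$, so that $\mathcal Q(L)\lesssim L$. Lemma~\ref{lem_cubic} and H\"older's inequality yield
\begin{equation}\label{holder}
\sum_{j\leq L}c_j(z)^2\lesssim\sum_{j\leq L}c_j(z)^{4/3}\lesssim\mathcal Q(L+1),\qquad\mathcal C(L)\lesssim L^{1/4}\mathcal Q(L+1)^{3/4}.
\end{equation}
For $l=0$, the left-hand side of \eqref{morawetz} dominates $\sum_{j<k}q_j(z)$ up to a constant. We apply \eqref{morawetz} with $l=h=0$ and the minimizing $k$ from \eqref{goodscale}, where we take $N=1$. For $L\geq7$ we obtain
$$
\mathcal Q(L)^2\lesssim1+L^{-1/2}\mathcal Q(11L)^{3/2}+\mathcal Q(11L)\lesssim\mathcal Q(11L).
$$
Iterating $r$ times gives $\mathcal Q(L)\leq C\,\mathcal Q(11^rL)^{2^{-r}}\leq C\,(C11^rL)^{2^{-r}}$, with $C$ independent of $r$ and $L$. We let $r\to\infty$ and conclude that $\mathcal Q$ is bounded.

ii) By \eqref{holder}, we now have $\sum_jc_j(0)^2<\infty$ and $\mathcal C(L)\lesssim L^{1/4}$. Letting $L\to\infty$ and then $N\to\infty$ in \eqref{goodscale}, we find
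$$
\liminf_{k\to\infty}\tilde m_k(0)=0.
$$
In \eqref{morawetz} we fix $l$ and $h$, and let $k\to\infty$ such that $\tilde m_{k+h}(0)\to0$. Then we let $h\to\infty$. After multiplication by $2^{l/2}$ we have
$$
\iint_{\R^{1+4}}\frac{|v|^4\dd x\dd t}{\big(1+2^{-l}(|t|+|x|^2)\big)^{1/2}}\lesssim\tilde m_l(0)+(l+1)2^{-l/2}.
$$
The left-hand side is non-decreasing in $l$, while the right-hand side tends to zero along a subsequence. Thus $\nabla\theta\equiv0$. Since $\partial_t\theta\in L^2$, it follows that $\psi\equiv0$, contradicting $E_c>0$.
\end{proof}

\section{The self-similar case}\label{sec_self}

Let $\psi$ be a minimal solution with property (S). The rescaled solutions $\psi^\mu(t,x)=\mu\psi(\mu^2t,\mu x)$, $\mu>0$, satisfy (S) with the same precompact set. By \eqref{constancy} they are uniformly bounded in $X([1,4])$. We first gain regularity, in the spirit of \cite{KTV}.

\begin{lemma}\label{lem_regular}
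For every $k$ we have $\sup_{\mu>0}\|\nabla\psi^\mu(1)\|_{H^k}<\infty$.
\end{lemma}
\begin{proof}
We omit the superscript $\mu$. All suprema below include the one over $\mu$.

i) Define
$$
b(N)=\sup_{t\geq1}N^{-1/3}\|\psi_N(t)\|_6,\qquad B(N)=\sup_M\min\{1,M/N\}^{1/4}b(M).
$$
Bernstein's inequality and (S) show that $b$ is bounded and tends to $0$ as $N\to\infty$. The same then holds for $B$. For $t\geq1$ we have $\|v_{\rm hi}\|_2\lesssim N^{-1}$, $\|v_{\rm lo}\|_6\lesssim N^{1/3}B(N)$ and
$$
\|v_{\rm hi}\|_{18/5}\leq\sum_{M>N/16}\|v_M\|_2^{1/3}\|v_M\|_6^{2/3}\lesssim N^{-1/9}B(N)^{2/3}.
$$
So \eqref{basic} with $q=6$ gives $b(N)\lesssim B(N)^2$. In particular, $b(M)\leq\frac12B(M)$ for all $M$ larger than some $N_0$. Since $\min\{1,M/N\}^{1/4}B(M)\leq B(N)$, we get $B(N)\leq C(N_0/N)^{1/4}+\frac12B(N)$. Hence $b(N)\lesssim N^{-1/2}$, that is, $\|\psi_N\|_{L^\infty L^6}\lesssim N^{-1/6}$ on $[1,4]$. By \eqref{strichartz} and Bernstein's inequality, also $\|\psi_N\|_{L^2L^{24}}\lesssim N^{-1/6}$ there. Interpolation yields
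\begin{equation}\label{gain}
\|\psi_N\|_{S([1,4])}\lesssim N^{-1/6}.
\end{equation}

ii) All space-time norms are now taken over $[1,4]$. Let
$$
\beta(N)=\sup\|P_NG\|_{L^1\dot H^1},\qquad\alpha(N)=\beta(N)+\sup\|\psi_N(1)\|_{\cH}\lesssim1.
$$
We split the first integral in \eqref{duhamel} into the intervals $[4^j,4^{j+1}]$ and rescale. This gives $\alpha(N)\lesssim\sum_{j\geq0}\beta(2^jN)$. Suppose that $\alpha(N)\lesssim N^{-\sigma}$ for $N\geq1$ and some $\sigma\geq0$. Let $N$ be large and $M\sim N^{1/4}$. By \eqref{strichartz}, \eqref{bilinear} and Duhamel's formula,
$$
\|v_{\rm hi}\|_{L^3L^3}\lesssim N^{-1-\sigma},\qquad\big\||v_{\rm hi}||v_{\leq M}|\big\|_{L^2L^2}\lesssim M^{1/2}N^{-3/2-\sigma}.
$$
In \eqref{para} we use $|v_{\rm lo}|\leq|v_{\leq M}|+|v_{>M}|+|v_{\rm hi}|$. With $\|v_{\leq M}\|_\infty\lesssim M$ and \eqref{gain}, we obtain
$$
\beta(N)\lesssim N\big(M^{3/2}N^{-3/2-\sigma}+N^{-1-\sigma}M^{-1/3}\big)\lesssim N^{-\sigma-1/12}.
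$$
Hence $\alpha(N)\lesssim N^{-\sigma-1/12}$, and the lemma follows by induction.
\end{proof}

Since $v(t)\rightharpoonup0$ as $t\to0$, we can normalize the phase by $\theta(t)=\int_0^t\partial_t\theta$. We introduce the variables $s=\log t$, $y=x/\sqrt t$, $r=|y|$, and set
$$
\theta(t,x)=\Theta(s,y),\qquad Z:=\Delta\theta-i\partial_t\theta=t^{-1}e^{ir^2/8}\zeta(s,y),\qquad\dot\Theta=\partial_s\Theta-\tfrac12y\cdot\nabla\Theta.
$$
Then $|\zeta|^2=|\Delta\Theta|^2+|\dot\Theta|^2$. The equation $(i\partial_t+\Delta)Z=\dv G$ becomes
\begin{equation}\label{oscillator}
i\partial_s\zeta+\Delta\zeta+\frac{r^2}{16}\zeta=f,\qquad|f|\lesssim|\nabla\Theta|^2|\nabla^2\Theta|.
\end{equation}

\begin{lemma}\label{lem_decay}
Uniformly in $s\in\R$ we have
$$
\|\jy\zeta\|_2+\|\nabla\zeta\|_2+\|\jy\Theta\|_{H^2}+\|\nabla\Theta\|_\infty\lesssim1,\qquad\nabla\Theta(s,y)\to0\quad\text{as }|y|\to\infty.
$$
\end{lemma}
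\begin{proof}
The energy density $e=\frac12|Z|^2+\frac12|v|^4$ satisfies
$$
\partial_te=\dv\big(\Delta\theta\,\nabla\partial_t\theta-\partial_t\theta\,\nabla\Delta\theta+\partial_t\theta\,G\big).
$$
Let $V_R(t)=\int\min\{|x|,R\}^2e\dd x$. By Lemma~\ref{lem_regular},
$$
|V_R'|\lesssim V_R^{1/2}\big(\|\nabla Z\|_2+\|v\|_6^3\big)\lesssim V_R^{1/2}t^{-1/2},
$$
and $V_R(0+)=0$ by (S). Hence $V_R(t)\lesssim t$ uniformly in $R$, and so $\||x|Z\|_2\lesssim t^{1/2}$. Integration in time gives $\|\theta\|_2\lesssim t$ and $\||x|\theta\|_2\lesssim t^{3/2}$. Thus $\jy\zeta$, $\jy\Delta\Theta$ and $\jy\Theta$ are bounded in $L^2$. Ellipticity and Lemma~\ref{lem_regular} give the other bounds. Finally, the functions $\nabla\Theta(s)$ are uniformly Lipschitz and form a precompact subset of $L^4$, so they vanish uniformly at infinity.
\end{proof}

The potential in \eqref{oscillator} is repulsive. We exploit this by a virial identity with exponential weights, as in the work of Froese and Herbst \cite{FH} on embedded eigenvalues.

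\begin{theorem}[No self-similar collapse]\label{thm_self}
No minimal solution has property {\rm(S)}.
\end{theorem}
\begin{proof}
The functions $\zeta(s)$ form a precompact subset of $L^2$ which stays away from $0$. So there are $\rho\in(0,1)$ and $c_*>0$ such that
\begin{equation}\label{lower}
\int_{r>2\rho}|\zeta(s)|^2\dd y\geq c_*\qquad\text{for all }s.
\end{equation}
Let $\tau$ be a large parameter. Constants may depend on $\rho$, but not on $\tau$. We regard $\chi$ as a function of the radius and define
$$
h(r)=\tau\chi(\tau^{-3}\log_+r),\qquad\varphi(r)=\int_0^rh(r')r'\dd r',\qquad w=e^\varphi\zeta,\qquad\omega=\jy e^\varphi.
$$
Then $h=\tau$ for $r\leq e^{\tau^3}$, and $|rh'|+|(r\partial_r)^2h|\lesssim\tau^{-2}$. The function $\varphi$ is non-decreasing and constant for large $r$. We write $[F]=s_*^{-1}\int_0^{s_*}\!\int F\dd y\dd s$, and $o(1)$ refers to $s_*\to\infty$ with $\tau$ fixed. By Lemma~\ref{lem_decay}, the integrations by parts below can be justified with a cut-off $\chi(y/R)$, $R\to\infty$, and the boundary terms in $s$ are $o(1)$.

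i) Let $\cA=y\cdot\nabla+2$, which is skew-symmetric. By \eqref{oscillator},
$$
i\partial_sw+\Delta w+\Big(\frac1{16}+h^2\Big)r^2w-2h\cA w-rh'w=e^\varphi f.
$$
We multiply by $-\overline{\cA w}$, take real parts and integrate. The first term is a derivative in $s$, and we get
$$
\Big[|\nabla w|^2+\Big(\frac{r^2}{16}+r^2h^2+r^3hh'-\frac12(r\partial_r)^2h\Big)|w|^2+2h|\cA w|^2\Big]=-\re\big[e^\varphi f\,\overline{\cA w}\big]+o(1).
$$
For large $\tau$, the terms with derivatives of $h$ are bounded by $r^2|w|^2/32$. We set
$$
\mathcal J=\big[|\nabla w|^2+(1+h^2)\jy^2|w|^2+h|\cA w|^2\big]<\infty,\qquad\mathcal E=\tau^4e^{\tau\rho^2}.
$$
The region $r\leq\rho$ contributes $O(\mathcal E)$ to the middle term of $\mathcal J$. Hence $\mathcal J\lesssim[e^\varphi|f||\cA w|]+\mathcal E+o(1)$. Since $[(h+\jy^{-2})|\cA w|^2]\lesssim\mathcal J$, Young's inequality and \eqref{oscillator} give
\begin{equation}\label{carleman}
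\mathcal J\lesssim\varepsilon(\tau)\big[\omega^2|\nabla^2\Theta|^2\big]+\mathcal E+o(1),\qquad\varepsilon(\tau)=\sup_{s,y}\frac{|\nabla\Theta|^4}{1+h\jy^2}.
\end{equation}
Here $\varepsilon(\tau)\to0$ as $\tau\to\infty$, by Lemma~\ref{lem_decay} and because $h=\tau$ for $r\leq e^{\tau^3}$.

ii) We recover $\nabla^2\Theta$ from $\zeta$. Let $\nu=1+h\jy$, so that $|\nabla\omega|\lesssim\nu\omega$ and $|\nabla\nu|\lesssim\nu$. Two integrations by parts show that
\begin{equation}\label{elliptic}
\big[\omega^2|\nabla^2\Theta|^2\big]\lesssim\big[\omega^2|\Delta\Theta|^2+\nu^2\omega^2|\nabla\Theta|^2\big]\lesssim\big[\omega^2|\Delta\Theta|^2+\nu^4\omega^2\Theta^2\big].
\end{equation}
The first term on the right is at most $\mathcal J$. For the second we use the weight $U=(1+h^3r^2)\omega^2$. For large $\tau$,
$$
rU'/U\geq2hr^2-3h^2r^2|rh'|\geq hr^2.
$$
Since $[U\Theta\dot\Theta]=\frac14[(4U+rU')\Theta^2]+o(1)$ and $|\dot\Theta|\leq|\zeta|$, Young's inequality gives
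$$
\big[(1+hr^2)U\Theta^2\big]\lesssim\Big[\frac{U|\zeta|^2}{1+hr^2}\Big]+o(1)\leq\mathcal J+o(1).
$$
For $r\geq\rho$ we have $\nu^4\omega^2\lesssim(1+hr^2)U$. Hence \eqref{elliptic} is bounded by $C(\mathcal J+\mathcal E)+o(1)$.

iii) We insert this into \eqref{carleman} and obtain $\mathcal J\lesssim\mathcal E+o(1)$ for all large $\tau$. On the other hand, \eqref{lower} gives $\mathcal J\geq c_*e^{2\varphi(2\rho)}=c_*e^{4\tau\rho^2}$. Letting $s_*\to\infty$, we get $e^{4\tau\rho^2}\lesssim\tau^4e^{\tau\rho^2}$, which is false for large $\tau$.
\end{proof}

\section{Global regularity and scattering}\label{sec_main}

\begin{theorem}[Global regularity and scattering]\label{thm_main}
Let $(u_0,u_1)$ be finite energy data on $\R^4$ with target $\Sp^1$, and let $E$ be their energy. Then \eqref{biwave} has a global weak solution $u=e^{i\theta}$ with the following properties.
\begin{enumerate}
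\item[(i)] We have $(\nabla u,\partial_tu)\in C(\R;\dot H^1\times L^2)$, the energy is conserved, and
$$
\|\nabla u\|_{L^3(\R;L^{12})}+\|\partial_tu\|_{L^3(\R^{1+4})}+\|\nabla^2\theta\|_{L^3(\R^{1+4})}\leq C(E).
$$
\item[(ii)] There are finite energy solutions $\theta^\pm$ of $\partial_t^2\theta^\pm+\Delta^2\theta^\pm=0$ such that
$$
\|\Delta(\theta-\theta^\pm)(t)\|_2+\|\partial_t(\theta-\theta^\pm)(t)\|_2\to0\qquad\text{as }t\to\pm\infty.
$$
\item[(iii)] If $\nabla^2u_0,u_1\in H^k$ for all $k$, then $u\in C^\infty(\R^{1+4})$.
\item[(iv)] Every weak solution in the sense of Definition~\ref{def_weak} with the same data coincides with $u$.
\end{enumerate}
\end{theorem}
\begin{proof}
Lemma~\ref{lem_cases} and Theorems~\ref{thm_liouville} and~\ref{thm_self} show that $E_c=\infty$. We write $u_0=e^{i\theta_0}$ and let $\psi$ be the solution of \eqref{nls} with $\psi(0)=\nabla\theta_0-i\nabla\Delta^{-1}(u_0\wedge u_1)$. It is global, and $\|\psi\|_{X(\R)}\leq C(E)$. The function $\theta(t)=\theta_0-\int_0^t\im\dv\psi$ satisfies $\nabla\theta=\re\psi$ and solves \eqref{plate}. Now (i)--(iii) follow from Lemma~\ref{lem_local}.

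To prove (iv), let $\tilde\psi$ correspond to another weak solution. The set of times at which $\tilde\psi=\psi$ contains $0$, and it is closed by weak continuity. Let $t_0$ belong to it. Then $E(\tilde\psi(t))\leq E(\tilde\psi(t_0))$ for all $t$. Both parts of the energy are weakly lower semicontinuous, so $\tilde\psi$ is strongly continuous at $t_0$. Given $\varepsilon>0$, we can therefore write, for $|t-t_0|\leq T$ and all small $T$,
$$
|\psi|^2+|\tilde\psi|^2=V_1+V_2,\qquad\|V_1\|_{L^\infty L^2}\leq\varepsilon,\qquad\|V_2\|_{L^\infty L^\infty}\leq C_\varepsilon.
$$
The difference $w=\tilde\psi-\psi$ vanishes at $t_0$ and solves a Schr\"odinger equation with source $\Pi(G(\tilde\psi)-G(\psi))\in L^\infty L^{4/3}$. By \eqref{strichartz} it belongs to $L^\infty L^2\cap L^2L^4$ on this interval, and
$$
\|w\|_{L^\infty L^2\cap L^2L^4}\lesssim\|V_1w\|_{L^2L^{4/3}}+\|V_2w\|_{L^1L^2}\lesssim\varepsilon\|w\|_{L^2L^4}+C_\varepsilon T\|w\|_{L^\infty L^2}.
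$$
Choosing first $\varepsilon$ and then $T$ small, we get $w=0$ near $t_0$. Hence the set is also open, and $\tilde\psi=\psi$. Since $\partial_t\theta=-\im\dv\psi$, the two maps coincide.
\end{proof}

\begin{remark}
If $\Sp^1$ is viewed as a great circle of $\Sp^m$, then the maps in Theorem~\ref{thm_main} solve \eqref{biwave} with target $\Sp^m$. General data with values in $\Sp^m$, $m\geq2$, are not covered. The global phase $\theta$ is used both in the reduction to \eqref{nls} and in the multiplier of Lemma~\ref{lem_morawetz}. The proof gives no explicit bound for $C(E)$.
\end{remark}

\end{document}
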